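# Sharp $L^p$ solvability and Schauder estimates for pseudo-differential operators of principal type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an operator of principal type in $\mathbb R^d$, $d\ge3$, which satisfies the Nirenberg–Treves condition $(P)$ is locally solvable in $L^p$-Sobolev spaces with a loss of $1+(d-2)|1/2-1/p|$ derivatives. We also prove that a subelliptic operator of principal type which loses $\delta$ derivatives in $L^2$ loses at most $d\delta/2$ derivatives in Hölder spaces. Both exponents are sharp. The results follow from endpoint estimates on Triebel–Lizorkin and Besov spaces.

## 1. Introduction and main results

Throughout, $d\ge2$, $D=-i\partial$ and $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$. A symbol $\mathfrak a$ belongs to $\mathcal S^m_{\rho,\rho'}$ if $|\partial_\xi^\alpha\partial_x^\beta\mathfrak a|\le C_{\alpha,\beta}(1+|\xi|)^{m-\rho|\alpha|+\rho'|\beta|}$, and it defines the operator
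$$T_{\mathfrak a}f(x)=(2\pi)^{-d}\int\mathfrak a(x,\xi)\widehat f(\xi)e^{ix\cdot\xi}d\xi .$$
We consider $P=T_{\mathfrak a}$ with $\mathfrak a\in\mathcal S^m_{1,0}$ and with a complex principal symbol $a$. Thus $a$ is homogeneous of degree $m$ in $\xi$, and $\mathfrak a-a\in\mathcal S^{m-1}_{1,0}$ for $|\xi|\ge1$. The operator is of *principal type* if $\partial_\xi a\ne0$ wherever $a=0$ and $\xi\ne0$.

Condition $(P)$ says that, for every nonvanishing homogeneous factor $e$, the function $\operatorname{Im}(ea)$ does not change sign along the null bicharacteristics of $\operatorname{Re}(ea)$. Condition $(\overline\Psi)$ forbids only the changes from $+$ to $-$.

Let $f=\sum_{k\ge0}f_k$, $f_k=\phi_k*f$, be a Littlewood–Paley decomposition. The Besov and Triebel–Lizorkin norms are
$$\|f\|_{B_p^{s,q}}=\|\{2^{ks}f_k\}\|_{l^q(L^p)},\qquad \|f\|_{F_p^{s,q}}=\|\{2^{ks}f_k\}\|_{L^p(l^q)} .$$
The Sobolev spaces are $L^p_s=F_p^{s,2}$ and $H^s=L^2_s$. The Hölder–Zygmund spaces are $\mathcal C^s=B_\infty^{s,\infty}$.

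Fefferman [6] showed that operators of type $(\rho,\rho)$ lose $d(1-\rho)|1/2-1/p|$ more derivatives in $L^p$ than in $L^2$. Park [19] found the sharp endpoint form of this result on $F_p^{s,q}$ and $B_p^{s,q}$. Such theorems give $L^p$ estimates for the equation $Pu=f$ when $P$ has a parametrix of type $(\rho,\rho)$. General operators of principal type have no such parametrix, and the two main theorems about them are $L^2$ theorems.

The first is due to Nirenberg and Treves [17] and to Beals and Fefferman [1]: under $(P)$, the equation $Pu=f\in H^s$ has a local solution in $H^{s+m-1}$.

The second is due to Egorov [4] and Hörmander [12, Chapter 27]. One calls $P$ *subelliptic with loss* $\delta<1$ if locally
$$\|u\|_{H^{m-\delta}}\lesssim\|Pu\|_{L^2}+\|u\|_{H^{m-1}},\qquad u\in C_c^\infty .$$
The best loss has the form $\delta=\kappa/(\kappa+1)$ with $\kappa$ an integer. The estimate holds with this $\delta$ if and only if $(\overline\Psi)$ holds and, at each zero of $a$, some iterated Poisson bracket of $\operatorname{Re}a$ and $\operatorname{Im}a$ with at most $\kappa+1$ factors is nonzero.

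For $p\ne2$ the wave operator shows that a further loss can occur [15]. For differential operators of first order, $L^p$ solvability under $(P)$ was proved by Hounie and his collaborators [13]. Hölder and $L^p$ regularity of subelliptic operators was studied by Guan [8] and Smith [23], mainly in two variables, and by Guan and Sawyer [9] for the oblique derivative problem. Fourier integral operators give $L^p$ estimates when the characteristic roots are real [22] or have imaginary part of one sign [21]. To our knowledge, neither of the two general theorems had a sharp counterpart outside $L^2$.

In this paper we prove such counterparts. Put
$$\gamma_p=(d-2)\,|1/2-1/p| .$$

**Theorem 1.1.** *Let $d\ge3$, $1<p<\infty$ and $s\in\mathbb R$. Suppose that $P$ is of principal type and satisfies $(P)$ near $x_0$. Then $x_0$ has a neighborhood $\Omega$ such that for every $f\in L^p_s$ there is $u\in L^p_{s+m-1-\gamma_p}$ with $Pu=f$ in $\Omega$.*

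For the finer results, call a pair of scales $(\mathcal X^s,\mathcal Y^s)$ *$p$-admissible* in the following cases, where $0<q_1,q_2\le\infty$. The conditions on $q_1,q_2$ are those of [19].

1. The pair is $(B_p^{s,q_1},B_p^{s,q_2})$ and $q_1\le q_2$.
2. The pair is $(F_p^{s,q_1},F_p^{s,q_2})$, $p=2$ and $q_1\le2\le q_2$.
3. The pair is $(F_p^{s,q_1},F_p^{s,q_2})$, $d\ge3$, $1<p<2$ and $p\le q_2$.
4. The pair is $(F_p^{s,q_1},F_p^{s,q_2})$, $d\ge3$, $2<p<\infty$ and $q_1\le p$.

**Theorem 1.2.** *Let $1<p<\infty$, $s\in\mathbb R$, and let $(\mathcal X^s,\mathcal Y^s)$ be $p$-admissible. Suppose that $P$ is of principal type and satisfies $(P)$ near $x_0$. Then $x_0$ has a neighborhood $\Omega$ such that*
$$\|u\|_{\mathcal Y^{s+m-1-\gamma_p}}\le C\|Pu\|_{\mathcal X^s},\qquad u\in C_c^\infty(\Omega).$$

**Theorem 1.3.** *Let $1<p\le\infty$, $s\in\mathbb R$, and let $(\mathcal X^s,\mathcal Y^s)$ be $p$-admissible. Suppose that, near $x_0$, $P$ is of principal type and subelliptic with loss $\delta=\kappa/(\kappa+1)$, $\kappa\ge1$. If $u\in\mathcal E'$ and $Pu\in\mathcal X^s$ near $x_0$, then $u\in\mathcal Y^{s+m-\delta-\delta\gamma_p}$ near $x_0$. In particular,*
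$$Pu\in\mathcal C^s\ \text{ near }x_0\quad\Longrightarrow\quad u\in\mathcal C^{s+m-d\delta/2}\ \text{ near }x_0 .$$

*Remark.* For differential operators $(P)$ is also necessary for local solvability [12, Section 26.4]. Thus Theorem 1.1 covers every locally solvable differential operator of principal type. The next two theorems show that its exponent is sharp for every $p$, and that the Hölder exponent in Theorem 1.3 is sharp for every $d$ and $\kappa$.

**Theorem 1.4.** *Let $d\ge3$. There is a differential operator of order $m=3$ and of principal type, with real principal symbol, for which the following holds. For all $1<p<\infty$, $s\in\mathbb R$ and $\gamma<\gamma_p$, the conclusion of Theorem 1.1 with $\gamma$ in place of $\gamma_p$ fails in every neighborhood of $0$.*

**Theorem 1.5.** *Let $\kappa\ge1$ and $\delta=\kappa/(\kappa+1)$. There is an operator $P$ of order $1$, everywhere of principal type and subelliptic with loss $\delta$, for which the following holds. For all $s\in\mathbb R$ and $\epsilon>0$ there is $u\in\mathcal E'$ with $Pu\in\mathcal C^s$ and $u\notin\mathcal C^{s+1-d\delta/2+\epsilon}$.*

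The proofs use no parametrix and no energy identity. A wave packet transform turns $P$ into its complex Hamilton field on the cosphere bundle. We estimate the transform pointwise, either by integrating along a curve or by a Cauchy formula on a surface. Maximal functions then give the $L^p$ bounds.

The wave packets are those of the second dyadic decomposition [5, 22], and the norms are single-frequency versions of those in [24, 10]. For real symbols the passage to the Hamilton field is known; see [11]. Phase space methods were applied to $(P)$ in $L^2$ by Lerner [14] and Tataru [26]. The covering in Section 3.3 is a form of the Beals–Fefferman decomposition. The limit symbol in Section 4 is Egorov's model (see [7, 12]), and the use of limit operators is in the spirit of Nourrigat [18].

Section 2 collects the tools. Theorems 1.1 and 1.2 are proved in Section 3, Theorem 1.3 in Section 4, and the sharpness results in Section 5. Section 6 contains some remarks.

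## 2. Preliminary results

### 2.1. Reductions

We take $x_0=0$. After composing with $(1+|D|^2)^{(1-m)/2}$ we may assume that $P$ has order $1$.

Let $\mathbb S=\mathbb R^d\times S^{d-1}$, with points $y=(x,\omega)$ and gradient $\nabla$. Unless another degree is given, "homogeneous" means smooth and homogeneous of degree one in $\xi$. We identify such a function $h$ with its restriction to $\mathbb S$ and put $[h]=|h|+|\nabla h|$. The Hamilton field $H_h=\partial_\xi h\cdot\partial_x-\partial_xh\cdot\partial_\xi$ projects to the field
$$V_h=(h\,\omega+\nabla_\omega h)\cdot\nabla_x-(\nabla_xh)^\perp\cdot\nabla_\omega$$
on $\mathbb S$, where $\perp$ denotes the projection onto $\omega^\perp$.

Replace $\mathfrak a(x,\xi)$ by $\mathfrak a(\varphi(x)x,\xi)$, where $\varphi$ is a cutoff with small support that equals $1$ near $0$. Since $P$ is of principal type, we obtain
$$|a|+|\nabla_\omega a|\gtrsim1\quad\text{on }\mathbb S. \tag{2.1}$$

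Call a symbol *reduced* if its spectrum in $x$ lies in a ball of radius $C(1+|\xi|)^{1/2}$ about the origin. Mollifying in $x$ shows that every symbol of type $(1,0)$ is reduced modulo $\mathcal S^{-\infty}$. Products of reduced operators are reduced. We assume that $\mathfrak a$ is reduced.

For $u$ supported near $0$, the last two changes alter $Pu$ by a Schwartz function whose seminorms are $O(\|u\|_{H^{-N}})$ for every $N$.

For $0<\theta\le1$ let $P^\theta$ have the symbol $\theta\mathfrak a(\theta x,\xi/\theta)$. Its principal symbol is $a(\theta x,\xi)$, and
$$P^\theta[u(\theta\,\cdot)]=\theta\,(Pu)(\theta\,\cdot). \tag{2.2}$$
The estimates of Section 2.2 hold for $P^\theta$ in place of $P$, uniformly in $\theta$ and with the same proofs.

### 2.2. The wave packet transform

Let $\lambda$ be large. Let $\mathcal B(\lambda)$ be the space of $L^p$ functions with spectrum in an annulus $|\xi|\approx\lambda$. The annulus will be enlarged a bounded number of times without comment. Let $\psi$ be a smooth radial cutoff at scale $\lambda$, supported away from $0$ and equal to $1$ on the annulus.

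Fix $0\le\chi\in C_c^\infty(\mathbb R)$ with $\chi(0)=1$, and put $\chi_\omega(\xi)=\chi(\lambda(1-\omega\cdot\xi/|\xi|))$. Let $d\nu(\omega)\approx\lambda^{(d-1)/2}d\omega$ be the multiple of surface measure for which $\int\chi_\omega^2\,d\nu=1$. Define
$$Wu(x,\omega)=\chi_\omega(D)u(x),\qquad RF=\int(\psi\chi_\omega)(D)F(\cdot,\omega)\,d\nu(\omega).$$
Then $RWu=u$ on $\mathcal B(\lambda)$. Norms on $\mathbb S$ are taken with respect to $dx\,d\nu$.

Put
$$\Delta(y,y')=1+\lambda|y-y'|^2+\lambda|\omega\cdot(x-x')|,\qquad \varpi(y)=1+\lambda^{1/2}|a(y)|,$$
$$F^*(y)=\lambda^d\int\Delta(y,y')^{-d-2}|F(y')|\,dx'd\omega' .$$
Define $F^{**}$ in the same way with the exponent $-d-1$. We have $\Delta(y,y')\approx\Delta(y',y)$ and $\varpi(y)\lesssim\Delta^{1/2}\varpi(y')$. The set $\{y':\Delta\le\rho\}$ has Lebesgue measure $O((\rho/\lambda)^d)$. By Schur's test,
$$\|F^{**}\|_p\lesssim\|F\|_p,\qquad\|\varpi^jF^*\|_p\lesssim\|\varpi^jF\|_p\quad(j=0,\pm1,\ 1\le p\le\infty). \tag{2.3}$$

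Write $\xi=\lambda\rho\,\omega+\lambda^{1/2}\eta$ with $\eta\perp\omega$. A multiplier $\mathfrak m$ is *adapted to $\omega$* if, as a function of $(\rho,\eta)$, it lies in a fixed bounded subset of $C_c^\infty((0,\infty)\times\omega^\perp)$. An example is $\psi\chi_\omega$. Adapted multipliers satisfy
$$|\mathfrak m^\vee(w)|\lesssim_N\lambda^{(d+1)/2}(1+\lambda|w|^2+\lambda|\omega\cdot w|)^{-N}. \tag{2.4}$$
Also $\mathfrak m\chi_{\omega'}=0$ unless $|\omega-\omega'|\lesssim\lambda^{-1/2}$. Hence the functional $F\mapsto\mathfrak m(D)RF(x)$ has kernel $O(\lambda^d\Delta^{-N})$ with respect to $dx'd\omega'$. In particular,
$$|\mathfrak m(D)RF(x)|\lesssim F^*(y),\qquad|\mathfrak m(D)u(x)|\lesssim(Wu)^*(y)\quad(u\in\mathcal B(\lambda)). \tag{2.5}$$
Only finitely many derivatives of $\mathfrak m$ are needed here. One consequence is that comparable values of $\lambda$ give equivalent norms $\|Wu\|_p$.

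For $u\in\mathcal B(\lambda)$ and $z\in\mathbb C$ put
$$U=Wu,\qquad U_z=W(e^{z|D|/\lambda}u),\qquad B(z)=(1+|z|)^{N_0}\max(e^{\operatorname{Re}z/N_0},e^{N_0\operatorname{Re}z}),$$
where $N_0$ is a large fixed number. The function $U_z$ is entire in $z$.

**Lemma 2.1.** *Let $h$ be homogeneous, let $\mathfrak m$ be adapted to $\omega$, and let $e$ be a reduced symbol of order $0$. Then, at $y=(x,\omega)$,*
$$|U_z|+|\partial_zU_z|\lesssim B(z)U^*,\qquad|WT_eu|\lesssim U^*, \tag{2.6}$$
$$|V_hU_z-i\lambda h\,\partial_zU_z|\lesssim B(z)\lambda^{1/2}[h]\,U^*, \tag{2.7}$$
$$|\mathfrak m(D)Pu(x)-a(y)\,\mathfrak m(D)|D|u(x)|\lesssim\lambda^{1/2}U^*, \tag{2.8}$$
$$|V_aU_z|\lesssim B(z)\big(U^*+(WPu)^*\big). \tag{2.9}$$

*Proof.* Write $\mathcal A$ for any adapted multiplier. The multiplier $\mathfrak m_z=\psi\chi_\omega e^{z|\xi|/\lambda}$ of $U_z$ satisfies the required bounds with the constant $B(z)$. So (2.5) gives the first part of (2.6).

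On the support of $\mathfrak m_z$, the function $\omega\cdot\xi-|\xi|$ has bounded derivatives in $(\rho,\eta)$. Hence $\omega\cdot\nabla_xU_z=i\lambda\partial_zU_z+O(B(z)U^*)$. For a unit vector $v\perp\omega$, both $(v\cdot\xi)\mathfrak m_z$ and $v\cdot\nabla_\omega\mathfrak m_z$ have the form $\lambda^{1/2}B(z)\mathcal A$. This proves (2.7).

For any reduced symbol $e$ we have $\mathfrak m(D)T_eu(x)=\mathfrak m^x(D)u(x)$, where
$$\mathfrak m^x(\xi)=\int\mathfrak m^\vee(w)e^{-iw\cdot\xi}e(x-w,\xi)\,dw .$$
On $|\xi|\approx\lambda$ this multiplier is supported within $O(\lambda^{1/2})$ of $\operatorname{supp}\mathfrak m$. Derivatives of the exponential in $(\rho,\eta)$ are absorbed by (2.4). So $\mathfrak m^x$ is adapted when $e$ has order $0$, which completes (2.6).

For $e=\mathfrak a$, expand to first order in $w$. The remainder is $O(\lambda|w|^2)$, and $\partial_\xi\mathfrak m=\lambda^{-1/2}\mathcal A$. Therefore
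$$\mathfrak m^x=\mathfrak m\,a(x,\cdot)-i\,\partial_\xi\mathfrak m\cdot\partial_xa(x,\cdot)+\mathcal A .$$
On the ray through $\omega$, the function $a(x,\xi)-\partial_\xi a(y)\cdot\xi$ vanishes to second order, and $\partial_xa(x,\xi)-|\xi|\partial_xa(y)$ vanishes. Hence
$$\mathfrak m^x=(\partial_\xi a(y)\cdot\xi)\,\mathfrak m-i|\xi|\,\partial_xa(y)\cdot\partial_\xi\mathfrak m+\mathcal A . \tag{2.10}$$
Since $\partial_\xi a(y)=a(y)\omega+\nabla_\omega a(y)$, this gives (2.8).

Finally, for any vector $v$, direct differentiation gives
$$\big(|\xi|\,v\cdot\partial_\xi+v^\perp\cdot\nabla_\omega\big)\chi_\omega=-\varrho\,\chi'(\varrho)\;v\cdot(\omega+\xi/|\xi|),\qquad\varrho=\lambda(1-\omega\cdot\xi/|\xi|).$$
Thus $|\xi|v\cdot\partial_\xi\mathfrak m_z=-v^\perp\cdot\nabla_\omega\mathfrak m_z+B(z)\mathcal A$. Now (2.10) yields
$$\mathfrak m_z(D)Pu=-iV_aU_z+O(B(z)U^*).$$
Since $Pu\in\mathcal B(\lambda)$, (2.9) follows from (2.5). ∎

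The next lemma expresses that only the region $|a|\lesssim\lambda^{-1/2}$ matters.

**Lemma 2.2.** *Let $1\le p\le\infty$.*

1. *For $u\in\mathcal B(\lambda)$ we have $\|\varpi^2Wu\|_p\lesssim\|Wu\|_p+\|WPu\|_p$.*
2. *Every $f\in\mathcal B(\lambda)$ can be written as $f=Pv+f'$, with $v,f'\in\mathcal B(\lambda)$ and $\|Wv\|_p+\|Wf'\|_p\lesssim\|\varpi^{-2}Wf\|_p$.*

*Proof.* By (2.8) with $\mathfrak m=\lambda|\xi|^{-1}\psi\chi_\omega$,
$$\varpi|U|\lesssim U^*+\lambda^{-1/2}(WPu)^* .$$
Apply this twice, using (2.3) and $\varpi\lesssim\lambda^{1/2}$. This proves (1).

Let $g=1/a$ where $|a|\ge\lambda^{-1/2}$, and $g=0$ elsewhere on $\mathbb S$. Put $v=|D|^{-1}R(g\,Wf)$. We have
$$|g|\lesssim\lambda^{1/2}\varpi^{-1},\qquad|a(y)g(y')-1|\lesssim\Delta(y,y')^{1/2}\varpi(y')^{-1}.$$
The kernel of $WR$ is $O(\lambda^d\Delta^{-N})$, and $WRWf=Wf$. Together with (2.8) this gives
$$\lambda^{1/2}|Wv|+|W(f-Pv)|\lesssim(\varpi^{-1}Wf)^* .$$
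Hence $\|Wv\|_p+\|\varpi^{j+1}W(f-Pv)\|_p\lesssim\|\varpi^jWf\|_p$ for $j=-2,-1$. Use this with $j=-2$, and then with $j=-1$ for the remainder. ∎

### 2.3. Comparison with $L^p$ norms

Fix $0<\delta\le1$ and $A\ge1$, with $A=1$ if $\delta=1$. For large $k$ put
$$\lambda_k=A2^{\delta k},\qquad\theta_k=2^{-k}\lambda_k\le1 .$$
Let $W_k$, $R_k$ and $\varpi_k$ be defined with $\lambda=\lambda_k$, but acting on $\mathcal B(2^k)$ and with $\psi$ at scale $2^k$. The dilation (2.2) with $\theta=\theta_k$ carries this setting to that of Section 2.2.

**Lemma 2.3.** *Let $f,f_k\in\mathcal B(2^k)$.*

1. *If $2\le p\le\infty$, then $\|W_kf\|_p\lesssim\|f\|_p\lesssim\lambda_k^{\gamma_p}\|\varpi_k^2W_kf\|_p$.*
2. *If $1<p\le2$, then $\lambda_k^{-\gamma_p}\|\varpi_k^{-2}W_kf\|_p\lesssim\|f\|_p\lesssim\|W_kf\|_p$.*
3. *If $d\ge3$, $2<p<\infty$ and $q>0$, then $\|\{f_k\}\|_{L^p(l^q)}\lesssim\|\{\lambda_k^{\gamma_p}\varpi_k^2W_kf_k\}\|_{l^p(L^p)}$.*
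4. *If $d\ge3$ and $1<p<2$, then $\|\{\lambda_k^{-\gamma_p}\varpi_k^{-2}W_kf_k\}\|_{l^p(L^p)}\lesssim\|\{f_k\}\|_{L^p(l^\infty)}$.*

The proof of (3) adapts the sharp function argument of Pramanik, Rogers and Seeger [20], on which the case $p>2$ of [19] also rests.

*Proof.* The operator $W_k\psi(D)$ is bounded on $L^2$ and on $L^\infty$, and its adjoint is $R_k$. This gives the unweighted inequalities.

Put $S_kF=R_k(\varpi_k^{-2}F)$. Then $f=S_k(\varpi_k^2W_kf)$, and the adjoint of $S_k$ is $\varpi_k^{-2}W_k\psi(D)$. By duality it suffices to estimate $S_k$ for $p\ge2$.

By (2.1), the part of a cap of radius $\rho$ on which $|a(x,\cdot)|\le\epsilon$ has measure $O(\epsilon\rho^{d-2})$. Hence
$$\int_{|\omega-\omega_0|\le\rho}\varpi_k(x,\omega)^{-2}d\nu(\omega)\lesssim(\lambda_k^{1/2}\rho)^{d-2}. \tag{2.11}$$
If $|F|\le1$, the functions $F_\omega=(\psi\chi_\omega)(D)[\varpi_k^{-2}F(\cdot,\omega)]$ satisfy $|F_\omega(x)|\lesssim\varpi_k(x,\omega)^{-2}$. So $S_k$ has norm $O(\lambda_k^{(d-2)/2})$ on $L^\infty$. Its norm on $L^2$ is $O(1)$. Interpolation proves (1) and (2).

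Now let $d\ge3$. Let $\mathbb E_l$ denote averaging over the dyadic cubes of side $2^{-l}$. Let $S_k^+F(x)$ be the supremum of $|S_kF|$ over the dyadic cube of side $2^{-k}$ containing $x$.

Suppose that $|F|\le1$ and that $Q$ has center $x_Q$ and side $2^{j-k}$, where $1\le2^j\le\lambda_k^{1/2}$. Take a Schwartz bump $\varphi_Q$ adapted to $Q$, with $|\varphi_Q|\ge1$ on $Q$ and spectrum in $|\xi|\le2^{k-j}$. Then $\|\varphi_QF_\omega\|_2\lesssim|Q|^{1/2}\varpi_k(x_Q,\omega)^{-2}$. The functions $\varphi_QF_\omega$ and $\varphi_QF_{\omega'}$ are orthogonal unless $|\omega-\omega'|\lesssim2^{-j}$. By the Plancherel–Pólya inequality and (2.11),
$$\|S_k^+F\|_{L^2(Q)}^2\lesssim\|\varphi_QS_kF\|_2^2\lesssim|Q|\,\lambda_k^{d-2}\,2^{-j(d-2)} .$$
Larger cubes can be subdivided. It follows that
$$\|\mathbb E_{k-j}S_k^+F\|_\infty\lesssim\lambda_k^{(d-2)/2}2^{-\delta j/4}\|F\|_\infty,\qquad0\le j\le k .$$
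Also $\|S_k^+F\|_2\lesssim\|F\|_2$. Given finitely many $F_k$, put $g_k=\lambda_k^{-\gamma_p}S_k^+F_k$. By Marcinkiewicz interpolation, for some $\epsilon>0$,
$$\|\mathbb E_{k-j}g_k\|_p\lesssim2^{-\epsilon j}\|F_k\|_p,\qquad0\le j\le k .$$

Let $0<q\le1$ and $H=\sum g_k^q$. Since $g_k$ is constant on dyadic cubes of side $2^{-k}$, the dyadic sharp function satisfies
$$H^\sharp\lesssim\sum_{j\ge1}\sup_{k\ge j}(\mathbb E_{k-j}g_k)^q+\mathcal M_{HL}\Big(\sum_k(\mathbb E_0g_k)^q\Big),$$
where $\mathcal M_{HL}$ is the Hardy–Littlewood maximal operator. Bound each supremum by an $l^p$ norm and use the Fefferman–Stein inequality in $L^{p/q}$ [25, Chapter IV]. We obtain $\|H\|_{p/q}\lesssim(\sum\|F_k\|_p^p)^{q/p}$. This proves (3), and the case $q=1$ gives (4) by duality. ∎

### 2.4. A Cauchy formula in the plane

The next lemma is a pointwise form of the planar estimates in [13].

**Lemma 2.4.** *Let $\alpha(t,s)\ge0$ be continuous, and Lipschitz in $s$ with constant $\ell$. Let $w\in C_c^1(\mathbb R^2)$ and $f=(\partial_t+i\alpha\partial_s)w$. Then, with $A(t)=\int_0^t\alpha(t',0)\,dt'$,*
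$$|w(0,0)|\lesssim\iint\frac{|f|+\ell|w|}{|s|+|A(t)|}\,ds\,dt . \tag{2.12}$$
*For $1<p<\infty$,*
$$\big\|\sup_t|w(t,\cdot)|\big\|_{L^p(\mathbb R)}\lesssim\int\big(\|f(t,\cdot)\|_p+\ell\|w(t,\cdot)\|_p\big)\,dt . \tag{2.13}$$

*Proof.* Put $Z=s-iA(t)-i\epsilon\operatorname{sgn}t$ and $I(t)=\int w/Z\,ds$. The jump of $I$ at $t=0$ equals $-\int I'(t)dt$, and it tends to $2\pi i\,w(0,0)$ as $\epsilon\to0$. For $t\ne0$, integration by parts gives
$$I'(t)=\int\frac{f+iw\,\partial_s\alpha}{Z}\,ds-i\int\frac{\alpha(t,s)-\alpha(t,0)}{Z^2}\,w\,ds .$$
This proves (2.12).

Put $\eta=|A(t)|+\epsilon$. The first kernel differs from $s^{-1}1_{|s|>\eta}$ by $O(\eta/(s^2+\eta^2))$. The second differs from $(\alpha(t,s)-\alpha(t,0))s^{-2}1_{|s|>\eta}$ by $\ell$ times such a term.

Apply this with an arbitrary point $(t_0,s_0)$ as the origin. Then $|I'(t)|$ is bounded, independently of $t_0$ and $\epsilon$, by the following functions evaluated at $s_0$: the maximal Hilbert transform of $f+iw\partial_s\alpha$, the maximal first Calderón commutator of $w$, and $\mathcal M_{HL}(|f|+\ell|w|)$, all taken at time $t$. These operators are bounded on $L^p$, the commutator with norm $O(\ell)$ [2, 3]. This proves (2.13). ∎

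### 2.5. The normal form

Let $y_0=(0,\omega_0)$ be a zero of $a$. After renumbering, $\partial_{\xi_1}a(y_0)\ne0$. By Euler's identity $\omega_0\ne\pm e_1$. The Malgrange preparation theorem [16] gives a factor $e$ of degree $0$, with $e(y_0)\ne0$, such that near $y_0$
$$ea=b+ic,\qquad b=\xi_1+b'(x,\xi_2,\dots,\xi_d),\qquad c=c(x,\xi_2,\dots,\xi_d),$$
with $b$ and $c$ real. We extend $e$ with compact support in $\mathbb S$, so that $b$ and $c$ are defined globally.

Apply (2.9) to $T_eP$, where $T_e$ is a reduced operator with principal symbol $e$. By (2.6), the continuous function $G=U^*+(WT_ePu)^*$ satisfies
$$|(V_b+iV_c)U_z|\lesssim B(z)G,\qquad\|G\|_p\lesssim\|Wu\|_p+\|WPu\|_p . \tag{2.14}$$

Let $\Phi_t=\exp(tV_b)$. For homogeneous $h$ put $h_t=h\circ\exp(tH_b)$. For $|t|\le1$ the Jacobian of $\Phi_t$ is comparable to $1$, and
$$V_{h_t}(F\circ\Phi_t)=(V_hF)\circ\Phi_t,\qquad|h_t|\approx|h|\circ\Phi_t,\qquad[h_t]\approx[h]\circ\Phi_t . \tag{2.15}$$
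The map $\Phi_t$ preserves the form $\omega\cdot dx$ up to a positive factor. So Taylor's formula gives
$$\Delta(\Phi_ty,\Phi_ty')\approx\Delta(y,y'). \tag{2.16}$$

Near $y_0$, every integral curve of $H_b$ differs from a null bicharacteristic only by a translation in $\xi_1$, and $c$ does not depend on $\xi_1$. Hence there are a neighborhood $\mathcal O$ of $y_0$ and $t_0>0$ such that, for $y\in\mathcal O$ and $|t|,|t'|\le t_0$,
$$c_t(y)\,c_{t'}(y)\ge0\qquad\text{under }(P), \tag{2.17}$$
$$c_t(y)>0,\ t<t'\ \Longrightarrow\ c_{t'}(y)\ge0\qquad\text{under }(\overline\Psi). \tag{2.18}$$
In the same range, $x_1(\Phi_ty)=x_1(y)+t$ and $V_{c_t}x_1=0$.

## 3. Proof of Theorems 1.1 and 1.2

The main step is an estimate with no loss of derivatives.

**Proposition 3.1.** *Assume $(P)$ and let $1<p<\infty$. There is $C$ such that, for all small $\tau>0$, all $\lambda\ge\lambda(\tau)$ and all $u\in\mathcal B(\lambda)$,*
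$$\|Wu\|_p\le C\tau\|WPu\|_p+C\|1_{|x|>\tau}Wu\|_p .$$

### 3.1. Localization

Put $U_{\rm out}=1_{|x|>\tau}U$. Let $\mathcal O$ be as in Section 2.5, and let $\zeta_0\in C_c^\infty(\mathcal O)$ with $0\le\zeta_0\le1$. Put $\zeta=\zeta_0\,\zeta_1(x_1/\tau)$, where $0\le\zeta_1\le1$ is smooth, equals $1$ on $[-2,2]$, and is supported in $[-3,3]$. We shall prove
$$\|\zeta U\|_p\lesssim\tau\|G\|_p+\|U_{\rm out}\|_p . \tag{3.1}$$
On a set where $|a|\gtrsim1$, Lemma 2.2(1) bounds the norm of $U$ by $C\lambda^{-1}(\|U\|_p+\|WPu\|_p)$. So (3.1) and a finite covering of $\{0\}\times S^{d-1}$ imply the proposition, after absorbing $C\tau\|U\|_p$.

Put $\widetilde U_z=\zeta U_z$, $\widetilde U=\zeta U$, and
$$G_1=G+U^{**}+\tau^{-1}U_{\rm out}^{**}.$$
We have $\zeta(y)-\zeta(y')\le C|y-y'|$ when $|x'|\le\tau$, and $\zeta(y)-\zeta(y')\le C\tau^{-1}|y-y'|$ always. Hence $\zeta U^*\le\widetilde U^*+C\lambda^{-1/2}G_1$.

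If $\lambda\ge\tau^{-4}$, $|x_1|\ge2\tau$ and $|x'|\le\tau$, then $\Delta\ge\tau^{-2}$. Hence $|\nabla\zeta|\,U^*\lesssim G_1$. So (2.14) and (2.7) give
$$|(V_b+iV_c)\widetilde U_z|\lesssim B(z)G_1,\qquad|V_h\widetilde U_z-i\lambda h\,\partial_z\widetilde U_z|\lesssim B(z)[h]\big(\lambda^{1/2}\widetilde U^*+G_1\big). \tag{3.2}$$

We estimate the larger function
$$S(y)=\sup_{|t|\le\tau}|\widetilde U(\Phi_ty)| .$$
For small $\tau$ its support lies in a fixed compact subset of $\mathcal O$ and in $\{|x_1|\le4\tau\}$. Put $J=[-8\tau,8\tau]$. If $y\in\mathcal O$ and $|x_1|\le4\tau$, then $\widetilde U_z(\Phi_ty)$ vanishes for $t$ near the ends of $J$. By (2.16),
$$\big\|\sup_{t\in J}\widetilde U^*\circ\Phi_t\big\|_p\lesssim\big\|\big(\sup_{t\in J}|\widetilde U\circ\Phi_t|\big)^*\big\|_p\lesssim\|S\|_p . \tag{3.3}$$

Let $L\ge1$ be a large number, to be fixed at the end, and put $\varepsilon=L\lambda^{-1/2}$. We assume $\varepsilon\le1$. Implicit constants below do not depend on $L$, $\tau$ or $\lambda$. Let $\mathcal G$ be the set of $y\in\operatorname{supp}S$ such that
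$$|\nabla c_t(y)|\le\varepsilon^{-1}|c_t(y)|+C_0\varepsilon\qquad\text{for all }t\in J,$$
where $C_0$ is a large constant depending only on $b$, $c$ and $\zeta_0$. Put $\mathcal N=\operatorname{supp}S\setminus\mathcal G$.

### 3.2. The estimate on $\mathcal G$

Let $y\in\mathcal G$ and $|t_*|\le\tau$. By (2.17), $c(\Phi_ty)$ has one sign. Put
$$z(t)=-\lambda\int_{t_*}^tc(\Phi_{t'}y)\,dt',\qquad v(t)=\widetilde U_{z(t)}(\Phi_ty).$$
Then
$$v'=(V_b+iV_c)\widetilde U_z-i\big(V_c\widetilde U_z-i\lambda c\,\partial_z\widetilde U_z\big).$$
By (2.15) and the definition of $\mathcal G$, we have $\lambda^{1/2}[c](\Phi_ty)\lesssim L^{-1}|z'(t)|+L$. So (3.2) gives
$$|v'(t)|\lesssim B(z(t))\big(L^{-1}|z'(t)|\,\widetilde U^*+LG_1\big)(\Phi_ty).$$
Integrate from $t_*$ to the right end of $J$ if $c\ge0$ on the curve, and to the left end otherwise. On this interval $z$ is monotone and nonpositive. The function $B$ is bounded and integrable on $(-\infty,0]$. Therefore
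$$S(y)\lesssim L^{-1}\sup_{t\in J}\widetilde U^*(\Phi_ty)+L\int_JG_1(\Phi_ty)\,dt .$$
By (3.3),
$$\|S\|_{L^p(\mathcal G)}\lesssim L^{-1}\|S\|_p+L\tau\|G_1\|_p . \tag{3.4}$$

### 3.3. The estimate on $\mathcal N$

Condition (2.17) has the following consequence in $\mathcal O$, for $t,t'\in J$:
$$c_{t'}(y')=0,\ \nabla c_{t'}(y')\ne0\quad\Longrightarrow\quad c_t(y')=0,\ \ \nabla c_t(y')\in[0,\infty)\,\nabla c_{t'}(y'). \tag{3.5}$$

The function $M(y)=\max_{t\in J}|\nabla c_t(y)|$ is bounded and Lipschitz, and $M>C_0\varepsilon$ on $\mathcal N$. Let $\epsilon_0$ be a small constant, chosen before $C_0$. By Whitney's covering lemma we can cover $\mathcal N$ by balls $\mathsf B$, with centers $y_{\mathsf B}\in\mathcal N$ and radii $\epsilon_0M(y_{\mathsf B})$, such that the balls $3\mathsf B$ lie in $\mathcal O$ and have bounded overlap.

Fix $\mathsf B$ and write $M=M(y_{\mathsf B})$. Choose $t_1\in J$ with $|\nabla c_{t_1}(y_{\mathsf B})|=M$, and put $g=c_{t_1}$. On $3\mathsf B$ we have $|\nabla g|\ge M/2$ and $|\nabla c_t|\le2M$. Hence
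$$\alpha(t,y)=\max\Big(0,\frac{\nabla c_t\cdot\nabla g}{|\nabla g|^2}\Big)$$
is bounded on $3\mathsf B$, and is Lipschitz in $y$ with constant $O(1/M)$.

Let $y\in\mathcal N\cap\mathsf B$. For some $t'\in J$ we have $|c_{t'}(y)|<\varepsilon|\nabla c_{t'}(y)|$ and $|\nabla c_{t'}(y)|>C_0\varepsilon$. If $C_0$ is large, $c_{t'}$ has a zero with nonzero gradient within $2\varepsilon$ of $y$. By (3.5), $g$ vanishes there. So $|g(y)|\le4\varepsilon M$.

Put $y(s)=\exp(sV_g)y$. The speed of this curve is $O(M)$, and $g$ is conserved by its Hamilton flow. Hence there is a constant $s_0>0$ such that
$$y(s)\in2\mathsf B,\qquad|g(y(s))|\le8\varepsilon M\qquad(|s|\le3s_0).$$
So $g$ has a zero $y''$ within $16\varepsilon$ of $y(s)$, and $y''\in3\mathsf B$ if $C_0$ is large. By (3.5), the function $c_t-\alpha(t,y'')g$ vanishes to second order at $y''$. Moreover $|\alpha(t,y'')-\alpha(t,y(s))|\lesssim\varepsilon/M$. With the coefficient $\alpha=\alpha(t,y(s))$ frozen, we conclude that
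$$[c_t-\alpha g](y(s))\lesssim\varepsilon,\qquad|(c_t-\alpha g)(y(s))|\lesssim\varepsilon^2 .$$

Put $w(t,s)=\widetilde U(\Phi_ty(s))$. Let $h$ be defined by $h_t=c_t-\alpha g$. By (2.15),
$$(\partial_t+i\alpha\partial_s)w=\big((V_b+iV_c)\widetilde U-iV_h\widetilde U\big)(\Phi_ty(s)).$$
Since $\lambda\varepsilon^2=L^2$, (3.2) and (2.6) give
$$|w|+|(\partial_t+i\alpha\partial_s)w|\lesssim L^2G_1(\Phi_ty(s)),\qquad t\in J,\ |s|\le3s_0 .$$
Here $\alpha(t,y(s))$ is Lipschitz in $s$ with constant $O(1)$. The function $w$ vanishes near the ends of $J$, because $x_1$ is constant along $y(s)$.

Let $\mathcal N'$ be the set of all points $y(s')$ with $y\in\mathcal N\cap\mathsf B$ and $|s'|\le s_0$. Multiply $w$ by a cutoff in $s$ centered at $s'$ and apply (2.13). For every $y'\in\mathcal N'$ we get
$$\int_{|s|\le s_0}S(e^{sV_g}y')^p\,ds\lesssim L^{2p}\tau^{p-1}\int_J\int_{|s|\le2s_0}G_1(\Phi_te^{sV_g}y')^p\,ds\,dt .$$
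Integrate over $y'\in\mathcal N'$. The flows have Jacobians comparable to $1$, so
$$\int_{\mathcal N\cap\mathsf B}S^p\lesssim L^{2p}\tau^{p-1}\int_J\int_{2\mathsf B}(G_1\circ\Phi_t)^p\,dt .$$
Summing over the balls gives $\|S\|_{L^p(\mathcal N)}\lesssim L^2\tau\|G_1\|_p$.

Add (3.4) and fix $L$ so large that the term $L^{-1}\|S\|_p$ is absorbed. Then $\|S\|_p\lesssim\tau\|G_1\|_p$. This proves (3.1) and Proposition 3.1. ∎

### 3.4. Summation over frequencies

We arrange this step so that it also applies in Section 4. Suppose that, for large $k$ and some $\tau_k\le\theta_k$,
$$\|W_ku\|_p\le C\tau_k\|W_kPu\|_p+C\|1_{|x|>\tau}W_ku\|_p,\qquad u\in\mathcal B(2^k). \tag{3.6}$$
Proposition 3.1 gives this with $\delta=1$, $\theta_k=1$ and $\tau_k=\tau$.

Let $Pu=f+g$ with $f,g\in\mathcal B(2^k)$. By Lemma 2.2(2) and (2.2), $f=Pv+f'$ with
$$\|W_kv\|_p+\theta_k\|W_kf'\|_p\lesssim\theta_k\|\varpi_k^{-2}W_kf\|_p .$$
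Applying (3.6) to $u-v$, we find
$$\|W_ku\|_p\lesssim\theta_k\|\varpi_k^{-2}W_kf\|_p+\tau_k\|W_kg\|_p+\|1_{|x|>\tau}W_ku\|_p . \tag{3.7}$$

Now let $u$ be supported in $|x|\le\tau/2$, and let $f=Pu$. Put $\mathbf u_k=\|W_ku_k\|_p$. Put $\mathbf f_k=\|W_kf_k\|_p$ if $p\ge2$, and $\mathbf f_k=\|\varpi_k^{-2}W_kf_k\|_p$ if $p<2$.

The difference $Pu_k-f_k$ is obtained by applying a commutator to $\sum_{|j-k|\le2}u_j$. This commutator is reduced and of order $0$, uniformly in $k$. For $u_k$, the last term of (3.7) is negligible by the decay of the kernels. So (2.6) and (3.7) give, for every $N$,
$$\mathbf u_k\le C\theta_k\mathbf f_k+C\tau_k\sum_{|j-k|\le2}\mathbf u_j+C_{N,\tau}2^{-kN}\|u\|_{H^{-N}} . \tag{3.8}$$
For $p\ge2$, Lemma 2.2(1) also gives
$$\|\varpi_k^2W_ku_k\|_p\lesssim\theta_k\mathbf f_k+\sum_{|j-k|\le2}\mathbf u_j . \tag{3.9}$$

*Proof of Theorem 1.2.* Let $u\in C_c^\infty$. Multiply (3.8) by $2^{ks}$ if $p\ge2$, and by $2^{k(s-\gamma_p)}$ if $p<2$. Take the $l^{q_1}$ norm in the Besov case, and the $l^p$ norm in the other cases. For small $\tau$ the middle term is absorbed. The finitely many small $k$ contribute $O(\|u\|_{H^{-N}})$.

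Now use (3.9) and Lemma 2.3. Use also $F_p^{s,q_1}\subset B_p^{s,p}$ for $q_1\le p$, and $B_p^{s,p}\subset F_p^{s,q_2}$ for $p\le q_2$. Returning to the original operator, we obtain
$$\|u\|_{\mathcal Y^{s+m-1-\gamma_p}}\lesssim\|Pu\|_{\mathcal X^s}+\|u\|_{H^{-N}} .$$

Suppose that the last term cannot be dropped on any neighborhood of $0$. Then there are $u^{(n)}$ of norm $1$, with supports shrinking to $0$, such that $Pu^{(n)}\to0$ in $\mathcal X^s$. For large $N$, a subsequence converges in $H^{-N}$ to some $u\ne0$ with $\operatorname{supp}u=\{0\}$ and $Pu=0$. Since $\widehat u$ is a polynomial, the wave front set of $u$ contains every $(0,\xi)$. This forces $a(0,\cdot)\equiv0$, which contradicts principal type. ∎

*Proof of Theorem 1.1.* The adjoint $P^*$ is of principal type and satisfies $(P)$. The Sobolev pair is $p'$-admissible and $\gamma_{p'}=\gamma_p$. By Theorem 1.2,
$$\|v\|_{L^{p'}_{-s}}\lesssim\|P^*v\|_{L^{p'}_{-s-m+1+\gamma_p}},\qquad v\in C_c^\infty(\Omega).$$
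The Hahn–Banach theorem gives the solution $u$. ∎

## 4. Proof of Theorem 1.3

From the Egorov–Hörmander theorem we use only the necessity of $(\overline\Psi)$ and of the bracket condition.

We work in the normal form of Section 2.5. A *bracket of length $j$* is a function $H_{h_1}\cdots H_{h_{j-1}}c$ with $h_i\in\{b,c\}$. By the Leibniz rule, the ideal generated by $\operatorname{Re}a$, $\operatorname{Im}a$ and their brackets with at most $\kappa+1$ factors is unchanged when $a$ is multiplied by a nonvanishing function. So, after shrinking $\mathcal O$, some bracket of length at most $\kappa+1$ is bounded away from zero on $\mathcal O$.

We now pass to $P^\theta$. In Sections 4.1–4.4, the letters $b,c$ denote $b(\theta x,\xi)$, $c(\theta x,\xi)$, and $\Phi_t$, $c_t$, $G$ refer to these functions. The statements (2.14), (2.15) and (2.18) hold uniformly in $\theta$, the last one where $(\theta x,\omega)\in\mathcal O$.

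Fix $1<p_0<p$ and put
$$\mathcal M_hF(y)=\sup_{0<r\le1}\frac1{2r}\int_{-r}^r|F(e^{tV_h}y)|\,dt,\qquad\mathcal MG=\big(\mathcal M_b\mathcal M_c\mathcal M_b(G^{p_0})\big)^{1/p_0}.$$
The flows have Jacobians comparable to $1$. Applying the one-dimensional maximal theorem on orbit segments and integrating, we get $\|\mathcal MG\|_p\lesssim\|G\|_p$, uniformly in $\theta$.

**Proposition 4.1.** *Let $\mathcal O'\Subset\mathcal O$ and $\epsilon>0$. If $K$ is sufficiently large, $\theta\le1/K$, $\lambda=K\theta^{-\kappa}$ and $u\in\mathcal B(\lambda)$, then*
$$|U(y)|\le\epsilon\,\mathcal MG(y)\qquad\text{whenever }(\theta x,\omega)\in\mathcal O' .$$

Suppose that this is false. Then there is a sequence of data $K\to\infty$, $\theta$, $u$, $y$ with
$$|U(y)|=1,\qquad\mathcal MG(y)\le1/\epsilon . \tag{4.1}$$
We suppress the index and pass to subsequences freely. Constants are uniform along the sequence, and $o(1)$ refers to its limit.

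### 4.1. Rescaling

Write $y=(x_y,\omega_y)$ and use the symplectic coordinates
$$X=\big(\lambda^{1/2}(x-x_y),\ \lambda^{-1/2}(\xi-\lambda\omega_y)\big).$$
We stay in a ball $|X|\le c_*\lambda^{1/2}$, with $c_*$ a small constant, on which (2.18) holds. There, for homogeneous $h$, the quantity $|\nabla_Xh|$ is comparable to $\lambda^{1/2}[h]$ at the corresponding point of $\mathbb S$.

Consider an expression built from the functions $c_t$, possibly at different times, by $j-1$ operations, each a Poisson bracket or a time derivative. It has the form $\theta^{j-1}h(\theta x,\xi)$, with $h$ in a bounded family of homogeneous functions. Since $\lambda\theta^{\kappa+1}\le1$,
$$\text{such expressions with }j\ge\kappa+2\text{ are }O(1),\text{ with all their }X\text{-derivatives}. \tag{4.2}$$
Since $\lambda\theta^\kappa=K$, the function
$$\mu(X)=\max\{|h(X)|^{1/j}:\ h\text{ a bracket of length }j\le\kappa+1\}$$
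satisfies $\mu\gtrsim K^{1/(\kappa+1)}\to\infty$.

For $r\to0$ put $f^r(t,X)=r\,c_{rt}(X)$. For bounded $t$,
$$|\partial_t^i\partial_X^\beta f^r|\lesssim r\lambda^{1-|\beta|/2}\quad\text{for all }i,\qquad|\partial_t^i\partial_X^\beta f^r|\lesssim r\quad\text{for }i>\kappa . \tag{4.3}$$
If $h$ is a bracket of length $j$, then $r^jh_{rt}$ is obtained from $f^r$ by the corresponding operations $\partial_t$ and $H_{f^r(t,\cdot)}$.

Define $r_0$ by
$$1/r_0=\max_{0\le i\le\kappa}\Big(|\partial_t^ic_t(0)|+|\partial_t^i\nabla_Xc_t(0)|\Big)^{1/(i+1)}\Big|_{t=0}.$$
Then $r_0\to0$. Otherwise all derivatives of $c_t(X)$ at $(0,0)$ would be bounded along a subsequence, and so would $\mu(0)$. By (4.3) we may assume that
$$f^{r_0}\to q_0(t)+\ell_0(t)\cdot X\quad\text{in }C^\infty_{\rm loc},$$
where $q_0$ and $\ell_0$ are polynomials, not both zero. In particular $\mu(0)\lesssim1/r_0$.

### 4.2. The case $\ell_0\equiv0$

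By (2.18), the nonzero polynomial $q_0$ does not change sign from $+$ to $-$. So $z(t)=-\int_0^tq_0$ tends to $-\infty$, at least linearly, as $t\to+\infty$ or as $t\to-\infty$. We treat the first case; the second is symmetric.

Put $v(t)=U_{z(t)}(\Phi_{r_0t}y)$. At the point $\Phi_{r_0t}y$ we have $r_0\lambda c\to q_0(t)$ and $r_0\lambda^{1/2}[c]\to0$. By (2.14) and (2.7), $|v'(t)|\le o(1)\,G(\Phi_{r_0t}y)$ on bounded intervals. Since $\mathcal M_bG(y)\le\mathcal MG(y)\lesssim1$, we obtain, for each fixed $R\ge1$,
$$1=|v(0)|\le\int_R^{R+1}|v|+\int_0^{R+1}|v'|\lesssim R\Big(\sup_{R\le t\le R+1}B(z(t))+o(1)\Big).$$
This is false for large $R$.

### 4.3. The case $\ell_0\not\equiv0$: the limit symbol

**Choice of the scale.** Fix $t_*$ and $L$ with
$$L|\ell_0(t_*)|>2|q_0(t_*)| . \tag{4.4}$$
Define $r$ and $X_1$ by
$$1/r=\min_{|X|\le L}\mu(X)=\mu(X_1),\qquad|X_1|\le L,$$
and put $f=f^r$. Then $r\to0$, $r_0\lesssim r$, and
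$$f^{r_0}(t,X)=(r_0/r)\,f(r_0t/r,X). \tag{4.5}$$

By (4.3), $\nabla_Xf(t,0)$ differs by $o(1)$ from a polynomial of degree at most $\kappa$. Its maximum on $[-1,1]$ is bounded below, since otherwise (4.5) would give $\ell_0\equiv0$. After division by this maximum it converges to a nonzero polynomial. Fix a closed interval $I\subset[-1,1]$ on which that polynomial has no zeros. By (4.1) we can choose $t_1\in I$ with
$$\mathcal M_c\mathcal M_b(G^{p_0})(\Phi_{rt_1}y)\lesssim1 . \tag{4.6}$$
Put
$$\sigma=f(t_1,\cdot),\qquad\sigma_0=\sigma(0),\qquad M=|\nabla_X\sigma(0)| .$$
Then $1\lesssim M\lesssim r\lambda^{1/2}$. We may assume that $t_1\to\bar t$ and $\nabla_Xf(t,0)/M\to\ell(t)$, a polynomial with $|\ell(\bar t)|=1$. We may also assume that $M$ is either bounded or tends to infinity.

**Coordinates.** Put $F(t,Z)=M^{-2}(f(t,MZ)-f(t,0))$. By (4.3), its $Z$-derivatives of order at least two are $O(r)$. So $F\to\ell(t)\cdot Z$ in $C^\infty_{\rm loc}$. After a fixed orthogonal symplectic change of variables, $\ell(\bar t)\cdot Z$ is the first momentum coordinate $\zeta_1$. We write $Z=(z_1,\zeta_1,Z')$.

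There are symplectic maps $\Lambda$, defined on balls that exhaust $\mathbb R^{2d}$, with
$$\Lambda(0)=0,\qquad\Lambda\to\mathrm{id}\ \text{ in }C^\infty_{\rm loc},\qquad F(t_1,\Lambda(Z))=\zeta_1 .$$
To construct them, solve $F(t_1,z,\partial_z\mathcal S)=\eta_1$ with $\mathcal S=\sum_{j\ge2}z_j\eta_j$ on $z_1=0$. Since $F(t_1,\cdot)\to\zeta_1$, the method of characteristics gives $\mathcal S\to z\cdot\eta$ in $C^\infty_{\rm loc}$. Let $\Lambda$ be generated by $\mathcal S$.

Now set
$$X=M\Lambda\big(s,\ (\sigma-\sigma_0)/M^2,\ X'/M\big).$$
Then $(s,\sigma,X')$ are symplectic coordinates, in which $\sigma$ is the function defined above, and $H_\sigma=\partial_s$.

The point $X_1$ has coordinates $(s_1,\sigma_1,X_1')$ with $s_1,X_1'=O(1)$ and $\sigma_1-\sigma_0=O(M)$. Let $h$ be a bracket of length $j$. The identity $r\mu(X_1)=1$, (4.2), and Taylor's formula in $t$ give $r^jh_{rt_1}(X_1)=O(1)$. In particular,
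$$\partial_t^i\partial_s^jf(t_1,X_1)=O(1)\qquad\text{for all }i,j . \tag{4.7}$$
Thus $\sigma_1=O(1)$ and $\sigma_0=O(M)$.

Expand $F(t,\Lambda(Z))$ to first order in $(\zeta_1,Z')$. Its $Z$-derivatives of order at least two tend to zero. We obtain
$$f=q(t,s)+\alpha(t,s)\,\sigma+\beta(t,s)\cdot X'+E . \tag{4.8}$$
Here $\alpha\to\alpha_\infty(t):=\ell(t)\cdot\ell(\bar t)$ in $C^\infty_{\rm loc}$. The remainder $E$ vanishes to second order on $\{\sigma=\sigma_0,\ X'=0\}$. For each fixed $R$, it tends to zero with all derivatives on the set
$$|t|,|s|,|X'|\le R,\qquad|\sigma|\le RM .$$

**Convergence.** By (4.2), $\partial_t^i\partial_s^jf=H_\sigma^j\partial_t^if\to0$ when $i+j>\kappa$. So the same derivatives of $q$ and $\beta$ tend to zero. With (4.7), Taylor's formula also shows that $f(t,s,\sigma_1,X_1')$ is locally bounded in $(t,s)$. Hence so is $q+\beta\cdot X_1'$.

By (2.18), $(t-t_1)f\ge0$ on $\{\sigma=0\}$. Evaluate this at $X'=X_1'\pm R\beta/|\beta|$. We get
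$$R|\beta|\le|q+\beta\cdot X_1'|+o(1)$$
for each fixed $R$. Therefore $\beta\to0$ and $q$ is locally bounded. We may assume that $q\to q_\infty$, a polynomial. Thus
$$f\to f_\infty=\alpha_\infty(t)\,\sigma+q_\infty(t,s)\quad\text{in }C^\infty_{\rm loc},\qquad\alpha_\infty(\bar t)=1,\quad q_\infty(\bar t,\cdot)=0 . \tag{4.9}$$

We need two more precise statements, both locally uniform in $(t,s)$:
$$M\min(\alpha,0)\to0, \tag{4.10}$$
$$\nabla_Xf-\alpha\nabla_X\sigma\to0\quad\text{on }\{\sigma=\sigma_0,\ X'=0\}. \tag{4.11}$$

For (4.10), note that by (2.18), $f\ge0$ at $\sigma=RM$ if $t\ge t_1$, and $f\le0$ at $\sigma=-RM$ if $t\le t_1$. In both cases (4.8) with $X'=0$ gives $RM\alpha\ge-|q|-o(1)$. Since $R$ is arbitrary, (4.10) follows.

The expression in (4.11) equals
$$(\partial_sq+\sigma_0\partial_s\alpha)\nabla_Xs+\beta\cdot\nabla_XX',$$
where $|\nabla_Xs|\lesssim1/M$ and $|\nabla_XX'|\lesssim1$. So we only need $\partial_sq/M\to0$. This is clear if $M\to\infty$. If $M$ is bounded, then $\partial_s^2f=M^2\partial_{z_1}^2(F\circ\Lambda)\to0$, so $q_\infty$ is affine in $s$. It has one sign for each $t$, hence it does not depend on $s$.

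**The polynomial $q_\infty$ is not zero.** Suppose that it is. Let $X_2$ be the point with $(s,\sigma,X')=0$. All brackets formed from $\alpha_\infty(t)\sigma$ vanish there, so $r\mu(X_2)\to0$ by (4.9). By the choice of $r$, $|X_2|>L$.

Since $|X_2|=(1+o(1))|\sigma_0|/M$, we get $LM\le2|\sigma_0|$. By (4.11) and (4.8),
$$L|\nabla_Xf(t,0)|\le2|\alpha(t,0)\sigma_0|+o(1)=2|f(t,0)|+o(1)$$
for bounded $t$. By (4.5), this contradicts (4.4).

**Monotonicity.** By (4.10), $\alpha_\infty\ge0$. The limit $f_\infty$ inherits (2.18), which means that $Q=q_\infty/\alpha_\infty$ is nondecreasing in $t$ on $\{\alpha_\infty>0\}$. So $Q$ has no real poles, and it is a polynomial in $s$ whose coefficients are real analytic in $t$. Since $Q(\bar t,\cdot)=0$ and $Q\not\equiv0$,
$$Q(1,s)-Q(-1,s)\ \text{ is a nonzero, nonnegative polynomial in }s . \tag{4.12}$$

### 4.4. The case $\ell_0\not\equiv0$: the contradiction

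**A weight.** Put
$$\mathcal L=\partial_t+i\alpha_\infty(t)\partial_s,\qquad\eta=\int_0^t\alpha_\infty,\qquad\mathsf z=s-i\eta .$$
Then $\mathcal L\mathsf z=0$. Since $\alpha_\infty$ is a nonzero, nonnegative polynomial, $t\mapsto\eta$ is a bijection of $\mathbb R$ with a Hölder continuous inverse.

By descending induction on the degree in $s$, there is a polynomial $\varphi(t,s)$ with $\mathcal L\varphi=q_\infty$. As a function of $(\eta,s)$, $\varphi$ is $C^1$ and $(\partial_\eta+i\partial_s)\varphi=Q$. Hence, in the sense of distributions,
$$(\partial_\eta^2+\partial_s^2)\operatorname{Re}\varphi=\partial_\eta Q\ge0 .$$
By (4.12), this measure has mass $\gtrsim R$ on $|\mathsf z|\le R/2$ for large $R$.

Let $H$ be holomorphic in $|\mathsf z|<R$ with $\operatorname{Re}H=\operatorname{Re}\varphi$ on the boundary. Jensen's formula gives $\operatorname{Re}(H(0)-\varphi(0))\gtrsim R$. Put
$$\Theta=H(\mathsf z)-\varphi-\big(H(0)-\varphi(0)\big).$$
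Then $\Theta(0,0)=0$ and $\mathcal L\Theta=-q_\infty$, and $\operatorname{Re}\Theta\le-2c_1R$ on $|\mathsf z|=R$ for some $c_1>0$. By Privalov's theorem on conjugate functions, $\Theta$ is Hölder continuous in $\mathsf z$ on the closed disc, with a fixed exponent and norm $O(R^C)$. Here and below $C$, $c_1$ and $c_2$ do not depend on $R$.

We can therefore choose a smooth cutoff $\chi_R(t,s)$, compactly supported in $|\mathsf z|<R$ and equal to $1$ at the origin, such that $|\nabla\chi_R|\lesssim R^C$ and $\operatorname{Re}\Theta\le-c_1R$ on $\operatorname{supp}\nabla\chi_R$. Then
$$|\nabla\chi_R|\,B(\Theta)\lesssim R^Ce^{-c_2R}. \tag{4.13}$$
The support of $\chi_R$ lies in a square $\mathcal R=\{|t|,|s|\le CR\}$.

**The equation on a surface.** Fix $R$. By (4.10) we can add a constant of size $o(1/M)$ to $\alpha$ and obtain $\widetilde\alpha\ge0$ on $\mathcal R$. Put
$$\Gamma(t,s)=\Phi_{rt}\,e^{sV_\sigma}y=\Phi_{r(t-t_1)}\,e^{rsV_c}\,\Phi_{rt_1}y .$$
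For fixed $(t,s)$, define the homogeneous function $h$ by $h_{rt}=f(t,\cdot)-\widetilde\alpha(t,s)\sigma$. By (2.15),
$$(\partial_t+i\widetilde\alpha\partial_s)(U_z\circ\Gamma)=\big(r(V_b+iV_c)U_z-iV_hU_z\big)\circ\Gamma .$$
The curve $e^{sV_\sigma}y$ is the projection of $\{\sigma=\sigma_0,\ X'=0\}$. All flows here run for time $O(r)$, so $|\xi|/\lambda\to1$ along them. By (4.8) and (4.11), at $\Gamma(t,s)$ we have $\lambda h\to q_\infty$ and $\lambda^{1/2}[h]\to0$. By (2.14) and (2.7), for bounded $z$,
$$(\partial_t+i\widetilde\alpha\partial_s)(U_z\circ\Gamma)=q_\infty\,\partial_zU_z\circ\Gamma+o(1)\,G\circ\Gamma .$$

Put $v(t,s)=U_{\Theta(t,s)}(\Gamma(t,s))$. Since $\mathcal L\Theta=-q_\infty$, the main terms cancel, and on $\operatorname{supp}\chi_R$
$$|(\partial_t+i\widetilde\alpha\partial_s)v|\le o(1)\,G\circ\Gamma,\qquad|v|\lesssim B(\Theta)\,G\circ\Gamma .$$

**The Cauchy formula.** We have $\partial_s\widetilde\alpha\to0$. Some derivative of $\alpha_\infty$ of order at most $\kappa$ is nonzero at $0$. The same derivative of $\widetilde\alpha(\cdot,0)$ is then bounded away from zero on a fixed interval about $0$. Since $\widetilde\alpha\ge0$, the standard sublevel set estimate gives
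$$\Big|\int_0^t\widetilde\alpha(t',0)\,dt'\Big|\gtrsim\min(1,|t|)^{\kappa+1}.$$
Apply (2.12) to $\chi_Rv$ and use (4.13):
$$1=|v(0,0)|\lesssim\big(R^Ce^{-c_2R}+o(1)\big)\iint_{\mathcal R}\frac{G\circ\Gamma}{|s|+\min(1,|t|)^{\kappa+1}}\,ds\,dt . \tag{4.14}$$

By (4.6),
$$\int_{|s|\le\rho}\int_{|t|\le CR}(G\circ\Gamma)^{p_0}\,dt\,ds\lesssim\rho R,\qquad0<\rho\le CR .$$
For $0<\epsilon'<1$, the kernel in (4.14) is at most $|s|^{\epsilon'-1}\min(1,|t|)^{-(\kappa+1)\epsilon'}$. Choose $\epsilon'$ with $(\kappa+1)\epsilon'p_0'<1$. Hölder's inequality on dyadic strips in $s$ then shows that the integral in (4.14) is $O(R^2)$.

Passing to the limit gives $1\lesssim R^Ce^{-c_2R}$, which is false for large $R$. This proves Proposition 4.1. ∎

### 4.5. End of the proof

Cover the zeros of $a(0,\cdot)$ by finitely many sets $\mathcal O'$, and use Lemma 2.2(1) elsewhere. For a small fixed $\tau$, Proposition 4.1 and (2.14) give
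$$\|1_{|\theta x|\le\tau}U\|_p\le C(\epsilon+\lambda^{-1})\big(\|U\|_p+\|WP^\theta u\|_p\big),$$
with $C$ independent of $\epsilon$, $K$ and $\theta$. Fix $\epsilon$ small, and then fix $K$.

In Section 2.3 take $\delta=\kappa/(\kappa+1)$ and $A=K^{1/(\kappa+1)}$. Then $\lambda_k\theta_k^\kappa=K$ and $\theta_k=A2^{-(1-\delta)k}\to0$. Undoing the dilation, we obtain (3.6) with $\tau_k=\theta_k$. Hence (3.7) holds.

Let $u$ be as in the theorem. We may assume that it is supported in $|x|<\tau/2$. Take cutoffs $\varphi^0,\varphi^1,\dots$ supported in a fixed small ball on which $Pu\in\mathcal X^s$, with $\varphi^0=1$ near $0$ and $\varphi^{i+1}=1$ near $\operatorname{supp}\varphi^i$. Modulo a Schwartz function,
$$P(\varphi^iu)=\varphi^iPu+E_i(\varphi^{i+1}u),$$
where $E_i$ is a reduced operator of order $0$.

Define $\mathbf u_k^i$ and $\mathbf f_k^i$ as in Section 3.4, from $\varphi^iu$ and $\varphi^iPu$. The proof of (3.8) gives, for every $N$,
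$$\mathbf u_k^i\lesssim\theta_k\mathbf f_k^i+\theta_k\sum_{|j-k|\le2}(\mathbf u_j^i+\mathbf u_j^{i+1})+2^{-kN}.$$
Since $u$ has finite order, $\mathbf u_k^i\lesssim2^{kN_1}$ with $N_1$ independent of $i$. Each iteration of the last inequality gains a factor $\theta_k$. After $n$ iterations, with $n$ large,
$$\mathbf u_k^0+\mathbf u_k^1\lesssim\theta_k\sum_{i\le n+1}\ \sum_{|j-k|\le2n}\mathbf f_j^i+2^{-kN}.$$
For $p\ge2$, the proof of (3.9) gives a bound of the same form for $\|\varpi_k^2W_k(\varphi^0u)_k\|_p$.

Since $\theta_k\lambda_k^{\gamma_p}\approx2^{-k(1-\delta-\delta\gamma_p)}$, Lemma 2.3 yields $\varphi^0u\in\mathcal Y^{s+1-\delta-\delta\gamma_p}$. For $p=\infty$ we have $\delta+\delta\gamma_p=d\delta/2$. ∎

## 5. Proof of Theorems 1.4 and 1.5

Write $x=(t,\bar x)$ and $\xi=(\xi_1,\bar\xi)$, with $\bar\xi=(\xi',\xi_d)\in\mathbb R^{d-2}\times\mathbb R$. Put $n=d-1$.

### 5.1. Proof of Theorem 1.4

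Let $\beta\in C_c^\infty(\mathbb R)$ be odd, with $\beta\ge0$ for $t>0$. We choose it so that each interval $(0,\epsilon)$ contains a point where $\beta>0$ and an open interval on which $\beta=0$. Put
$$P=D_t|D|^2-\beta(t)D_d|D'|^2 .$$
Its symbol is real, with $\xi_1$-derivative $3\xi_1^2+|\bar\xi|^2>0$, and $P^*=P$.

By the uniform boundedness principle, solvability with the exponent $\gamma$ implies an a priori estimate for $P^*$ in the dual spaces. So it suffices to disprove
$$\|u\|_{L^p_{s+2-\gamma}}\lesssim\|Pu\|_{L^p_s},\qquad u\in C_c^\infty(\Omega), \tag{5.1}$$
for all $p$, $s$, $\gamma<\gamma_p$ and $\Omega\ni0$.

Let $\rho(t,\bar\xi)$ be the real root of $\rho(\rho^2+|\bar\xi|^2)=\beta(t)\xi_d|\xi'|^2$. It is simple and odd in $t$, and it vanishes where $\beta$ does. Fix a small $t_0>0$ in an open interval $I\subset(0,\infty)$ on which $\beta=0$, and put $\varphi=\int_{t_0}^t\rho$. Then $\varphi=0$ for $t\in I\cup(-I)$. At $\bar\xi=(0,1)$, the Hessian $\partial_{\xi'}^2\varphi$ is $2\int_{t_0}^t\beta$ times the identity.

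Geometric optics gives an elliptic symbol $\mathfrak b(t,\bar\xi)$ of order $0$ such that
$$v=\int e^{i(\bar x\cdot\bar\xi+\varphi(t,\bar\xi))}\,\mathfrak b(t,\bar\xi)\,\psi(\bar\xi/\lambda)\,d\bar\xi$$
satisfies $Pv=O(\lambda^{-\infty})$. Here $\psi$ is a bump supported near $(0,1)$. Clearly $\|v(t)\|_2^2\approx\lambda^n$.

At times where $\varphi=0$, we have $\|v(t)\|_p\approx\lambda^{n/p'}$.

On a compact set of times where $\int_{t_0}^t\beta\ne0$, stationary phase in $\xi'$ gives $\|v(t)\|_\infty\lesssim\lambda^{n-(d-2)/2}$, provided that $\operatorname{supp}\psi$ is small. By Hölder's inequality, at such times
$$\|v(t)\|_p\lesssim\lambda^{n/p'-\gamma_p}\quad(p\ge2),\qquad\|v(t)\|_p\gtrsim\lambda^{n/p'+\gamma_p}\quad(p\le2).$$
All the upper bounds hold for any amplitude of order $0$.

Put $u=\chi(t)\chi_1(\bar x)v$. Since $v$ is negligible for $|\bar x|\ge Ct_0$ when $|t|\le2t_0$, the cutoff $\chi_1$ produces only negligible errors if $t_0$ is small. We choose $\chi$, supported in $|t|\le2t_0$, as follows.

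If $p\le2$, take $\chi=1$ on $[-t_0,t_0]$ with $\operatorname{supp}\chi'\subset I\cup(-I)$.

If $p>2$, first choose $t_0$ close to the right end of a maximal interval $I$. Then take $\chi=1$ near $t_0$, with $\int_{t_0}^t\beta\ne0$ on $\operatorname{supp}\chi'$.

Up to negligible terms, $Pu$ has the same form as $v$, with an amplitude of order $2$ supported in $\operatorname{supp}\chi'$. In both cases
$$\|Pu\|_p\lesssim\lambda^{2-\gamma_p}\|u\|_p .$$
Up to negligible terms, $u$ and $Pu$ have spectrum in $|\xi|\approx\lambda$. So (5.1) forces $\gamma\ge\gamma_p$. ∎

### 5.2. Proof of Theorem 1.5

Let $g(\xi)$ be homogeneous, with $0\le g\le|\bar\xi|$ and $g=|\bar\xi|$ for $|\xi_1|\le2|\bar\xi|$. Let $\vartheta(t)$ be smooth and nondecreasing, equal to $t$ near $0$ and constant near $\pm\infty$. Let $P$ have the symbol
$$a=\xi_1-g(\xi)+i\vartheta(t)^\kappa g(\xi),\qquad|\xi|\ge1 .$$
Its zeros are given by $t=0$ and $\xi_1=|\bar\xi|$. There $\partial_{\xi_1}a=1$ and $H_{\operatorname{Re}a}^\kappa\operatorname{Im}a\ne0$. Condition $(\overline\Psi)$ holds, since it may be checked with the factor $e=1$ [12, Section 26.4]. So $P$ is subelliptic with loss $\delta$.

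Put $\theta=\lambda^{-1/(\kappa+1)}$ and
$$u=\chi(t/\theta)\,\chi_1(\bar x)\int\exp\Big(i\bar x\cdot\bar\xi+it|\bar\xi|+\frac{t^{\kappa+1}|\bar\xi|}{\kappa+1}\Big)\psi(\bar\xi/\lambda)\,d\bar\xi .$$
Here $\chi$ and $\chi_1$ are cutoffs equal to $1$ near $0$, and $\psi\ge0$ is a bump supported in an annulus. Then $u(0)\approx\lambda^n$.

Up to negligible terms, the spectrum of $u$ lies where $|\bar\xi|\approx\lambda$ and $|\xi_1|\le2|\bar\xi|$. The integral is annihilated by $D_t-|\bar D|+it^\kappa|\bar D|$. So the only contribution to $Pu$ that is not negligible comes from differentiating $\chi(t/\theta)$.

There $|t|\approx\theta$, and the real exponential is a smooth function of $(t/\theta,\bar\xi/\lambda)$. Stationary phase gives
$$\|Pu\|_\infty\lesssim\theta^{-1}\lambda^n(\theta\lambda)^{-(d-2)/2}=\lambda^{n+1-d\delta/2}.$$
Letting $\lambda\to\infty$, we see that for large $N$ the estimate
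$$\|u\|_{\mathcal C^{s+1-d\delta/2+\epsilon}}\lesssim\|Pu\|_{\mathcal C^s}+\|u\|_{H^{-N}}$$
fails for functions supported in a fixed ball. The closed graph theorem completes the proof. ∎

## 6. Additional remarks

The $L^2$ estimates of Beals–Fefferman and of Egorov–Hörmander are not used in Sections 2–4. The case $p=2$ therefore gives other proofs of the sufficiency of $(P)$ and of the sufficiency part of the theorem on subellipticity.

Theorem 1.1 with large $p$, combined with the Sobolev embedding, gives solvability in Hölder spaces. Under $(P)$, for $d\ge3$ and every $\epsilon>0$, the equation $Pu=f\in\mathcal C^s$ has a local solution in $\mathcal C^{s+m-d/2-\epsilon}$.

For $d\ge3$ and finite $p\ne2$, we do not claim that the exponent in Theorem 1.3 is optimal. The example of Section 5.2 suggests that the optimal exponent there is tied to cone multiplier estimates. In Section 5.1 the intervals on which $\beta$ vanishes rule out any gain of that kind. We also do not treat pseudo-differential operators which satisfy only the one-sided sign condition and are not subelliptic.

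## References

1. R. Beals and C. Fefferman, *On local solvability of linear partial differential equations*, Ann. of Math. 97 (1973).
2. A. P. Calderón, *Commutators of singular integral operators*, Proc. Nat. Acad. Sci. USA 53 (1965).
3. R. R. Coifman and Y. Meyer, *On commutators of singular integrals and bilinear singular integrals*, Trans. Amer. Math. Soc. 212 (1975).
4. Yu. V. Egorov, *Subelliptic operators*, Russian Math. Surveys 30 (1975).
5. C. Fefferman, *A note on spherical summation multipliers*, Israel J. Math. 15 (1973).
6. C. Fefferman, *$L^p$ bounds for pseudo-differential operators*, Israel J. Math. 14 (1973).
7. C. Fefferman, *The uncertainty principle*, Bull. Amer. Math. Soc. 9 (1983).
8. P. Guan, *Hölder regularity of subelliptic pseudodifferential operators*, Duke Math. J. 60 (1990).
9. P. Guan and E. Sawyer, *Regularity estimates for the oblique derivative problem*, Ann. of Math. 137 (1993).
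10. A. Hassell, P. Portal and J. Rozendaal, *Off-singularity bounds and Hardy spaces for Fourier integral operators*, arXiv:1811.11376.
11. A. Hassell and J. Rozendaal, *$L^p$ and $\mathcal H^p_{FIO}$ regularity for wave equations with rough coefficients*, arXiv:2010.13761.
12. L. Hörmander, *The Analysis of Linear Partial Differential Operators IV*, Springer, 1985.
13. J. Hounie and E. Perdigão de Lemos, *On local solvability in $L^p$ of first-order equations*, J. Math. Anal. Appl. 197 (1996); J. Hounie and M. E. Moraes Melo, *Local a priori estimates in $L^p$ for first order linear operators with nonsmooth coefficients*, Manuscripta Math. 94 (1997).
14. N. Lerner, *Metrics on the Phase Space and Non-Selfadjoint Pseudo-Differential Operators*, Birkhäuser, 2010.
15. W. Littman, *The wave operator and $L_p$ norms*, J. Math. Mech. 12 (1963).
16. B. Malgrange, *Ideals of Differentiable Functions*, Oxford University Press, 1966.
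17. L. Nirenberg and F. Treves, *On local solvability of linear partial differential equations I, II*, Comm. Pure Appl. Math. 23 (1970).
18. J. Nourrigat, *Subelliptic systems*, Comm. Partial Differential Equations 15 (1990).
19. B. J. Park, *On the boundedness of pseudo-differential operators on Triebel–Lizorkin and Besov spaces*, J. Math. Anal. Appl. 461 (2018).
20. M. Pramanik, K. M. Rogers and A. Seeger, *A Calderón–Zygmund estimate with applications to generalized Radon transforms and Fourier integral operators*, Studia Math. 202 (2011).
21. M. Ruzhansky, *On local and global regularity of Fourier integral operators*, arXiv:0802.2142.
22. A. Seeger, C. D. Sogge and E. M. Stein, *Regularity properties of Fourier integral operators*, Ann. of Math. 134 (1991).
23. H. F. Smith, *Parametrix construction for a class of subelliptic differential operators*, Duke Math. J. 63 (1991).
24. H. F. Smith, *A Hardy space for Fourier integral operators*, J. Geom. Anal. 8 (1998).
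25. E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.
26. D. Tataru, *On the Fefferman–Phong inequality and related problems*, Comm. Partial Differential Equations 27 (2002).
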